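\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,ruled]{algorithm2e}
\usepackage{hyperref}

\newcommand{\TSP}{\mathrm{TSP}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tspest}{\textsc{Tour-Est}}
\newcommand{\tspsep}{\textsc{Tour-Sep}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cl}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{obs}[theo]{Observation}
\newtheorem{problem}[theo]{Problem}
\newtheorem{rem}{Remark}

\title{Twice the Spanning Tree is not the Last Word\\ for Sublinear Metric TSP!}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of estimating the cost of an optimal traveling salesman tour in an $n$-point metric that is given by a distance oracle. Doubling an estimate of the minimum spanning tree weight gives a $(2+\varepsilon)$-approximation with $\tO(n)$ queries. Whether a constant below $2$ is attainable with $o(n^2)$ queries has been open; it was known for special metrics, and when a minimum spanning tree is supplied with the input. We answer the question for every metric, with no extra input: $\tO(n^{2-1/53})$ queries suffice for a $(2-\varepsilon_0)$-approximation, where $\varepsilon_0>0$ is an absolute constant. The approach resembles an idea from random order streaming. A small random sample of the points, compared against all other points, accounts for the objects of high degree, and the objects of low degree can be inspected exactly. We use this division to measure how much a tour can save over a doubled spanning tree, without ever finding the tree.
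\end{abstract}

\noindent{\bf Keywords:} Sublinear algorithms, Traveling salesman problem, Query complexity, Random sampling.

\section{Introduction}\label{sec:intro}

The \emph{metric traveling salesman problem} (TSP) asks for a shortest closed tour through $n$ points of a metric space. If $W$ is the weight of a minimum spanning tree (MST), the optimal tour has cost between $W$ and $2W$, and Christofides' algorithm finds a tour within a factor $3/2$ of the optimum~\cite{Chr76}. That algorithm reads all $\binom n2$ distances. Reading a constant fraction of them is unavoidable if one has to output a good tour or tree~\cite{Ind99}, so sublinear algorithms aim at the \emph{cost} alone. Czumaj and Sohler~\cite{CS09} showed that $\tO(n)$ distance queries give a $(1\pm\varepsilon)$-estimate of $W$, and hence a $(2+\varepsilon)$-estimate of the tour cost. Can the factor $2$ be beaten with $o(n^2)$ queries? The question appears in the list of open problems in sublinear algorithms~\cite{Sub} and motivates the works~\cite{CKK20,CKT23,BRRS24}, which answer it under additional assumptions on the input.

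We answer it with no assumption beyond the triangle inequality. Our approach resembles that of a paper on a different subject. Bhattacharya, Bishnu, Mishra and Upasana~\cite{BBMU20} count the monochromatic edges of a graph whose vertices arrive in random order. They store the first few vertices as a random sample and compare every vertex against it. A vertex of high degree is recognized and measured by its neighbors in the sample. The vertices of low degree are handled by finding the exact degrees of the sampled ones and scaling up. In a metric, comparing all points against a sample of size $n/k$ takes only $n^2/k$ queries. We show that a similar high/low division, applied both to the MST and to a graph of possible shortcuts, is enough to tell whether the optimal tour is much shorter than $2W$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and the query model}

\noindent{\bf Notations.} The input is a metric $d$ on a set $X$ of $n$ points. For $S\subseteq X$, $\TSP(S)$ is the cost of an optimal tour of $S$. We order the pairs of points by length, break ties by index, and call this order $\prec$. The MST with respect to $\prec$ is $T$, and its weight is $W$. The path of $T$ between $u$ and $v$ is $T[u,v]$, and $T\langle S\rangle$ is the smallest subtree of $T$ containing $S$. Every edge of $T[u,v]$ has length at most $d(u,v)$. For sets $J,Y$ of edges, $w(J)$ is the total length of $J$, and $w_Y(J)=w(J\setminus Y)$; we think of the edges of $Y$ as \emph{cancelled}. The size of a minimum vertex cover of a graph $H$ is $\vc(H)$.

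The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$, and ``with high probability'' means with probability $1-o(1)$. We omit floors and ceilings. We assume that $n$ exceeds a large constant, as otherwise all distances can be read.

\medskip
\noindent{\bf The query model.} A query names two points and returns their distance. Queries may be adaptive, and we count only queries (see Remark~\ref{rem:time} for the running time). To \emph{scan} a point is to query its distances to all other points.

\subsection{Problem definitions, results and the ideas}\label{sec:ideas}

\noindent{\bf Problem definition.} We consider an estimation problem and a decision problem.

\begin{problem}[\tspest]
Given query access to $d$ and a factor $\alpha>1$, output a number $Z$ with $\TSP(X)\le Z\le\alpha\cdot\TSP(X)$.
\end{problem}

\begin{problem}[\tspsep]
Given query access to $d$ and a small $\gamma>0$, distinguish the case $\TSP(X)\ge(2-\gamma)W$ from the case $\TSP(X)<1.6\,W$.
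\end{problem}

\begin{rem}
Since $W$ can be estimated accurately, solving \tspsep{} for any constant $\gamma>0$ solves \tspest{} for a constant $\alpha<2$.
\end{rem}

\noindent{\bf The results and the ideas involved.} Table~\ref{tab:results} places our result among the earlier ones. To our knowledge, the first row was the best bound for general metrics with $o(n^2)$ queries.

\begin{table}[thb]
\centering\small
\begin{tabular}{l||c|c|l}
Input & Factor & Queries & Reference\\ \hline\hline
Any metric & $2+\varepsilon$ & $\tO(n)$ & \cite{CS09}\\
Metric of an unweighted graph & $11/6+\varepsilon$ & $\tO(n)$ & \cite{BRRS24}\\
Distances in $\{1,2\}$ & $3/2+\varepsilon$ & $\tO(n)$ & \cite{BRRS24}\\
Metric with a spanning tree of unit edges & $2-\Omega(1)$ & $\tO(n^{1.5})$ & \cite{CKT23}\\
Any metric, MST supplied & $2-\Omega(1)$ & $\tO(n^{1.5})$ & \cite{CKT23}\\ \hline
{\bf Any metric} & $2-\Omega(1)$ & $\tO(n^{2-1/53})$ & Sec.~\ref{sec:main}, Thm.~\ref{thm:main}\\ \hline
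\end{tabular}
\caption{Upper bounds for \tspest. Here $\varepsilon>0$ is any constant.}
\label{tab:results}
\end{table}

A tour beats the doubled tree when it can replace long tree paths by short direct edges. Chen, Khanna and Tan~\cite{CKT23} made this precise through their \emph{cover advantage}. Their query algorithm for general metrics needs $T$ to be given, and $T$ cannot be found with $o(n^2)$ queries. We measure the possible savings through three quantities, none of which needs all of $T$.

The first quantity concerns the edges of $T$ that have many points on both sides. Such edges separate the points of a random sample, so the savings along them show up in the optimal tour of the sample. The second concerns small subtrees of $T$. Section~\ref{sec:local} shows how to recover the small subtree around a given point, so we can inspect a few such subtrees exactly and scale up.

The third quantity concerns shortcuts that pay off only because they serve two different subtrees at once. These shortcuts compete for the subtrees, and we reduce the competition to vertex cover problems in Section~\ref{sec:main}. The resulting graphs can be dense, and it is expensive to learn even one of their vertices. Section~\ref{sec:phi} deals with the high degree vertices by comparing them against the first few vertices of a random order, and explores the low degree ones exactly.

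The highlights are the following.
\begin{itemize}
\item The factor $2$ can be beaten in every metric with polynomially fewer than $n^2$ queries.
\item After subquadratic preprocessing, the exact MST can be accessed locally, except for its long edges and a part of negligible weight.
\item The three quantities are small when the tour cost is very close to $2W$, and their being small certifies a tour cost well above $W$.
\end{itemize}

\subsection{Prior works on sublinear estimation of the tour cost}

Chen, Kannan and Khanna~\cite{CKK20} were the first to beat the factor $2$ with $o(n^2)$ queries, for metrics of unweighted graphs and for distances in $\{1,2\}$. They also proved that some constant factor above $1$ requires $\Omega(n^2)$ queries. Behnezhad, Roghani, Rubinstein and Saberi~\cite{BRRS24} improved the factors for both classes. The closest work to ours is that of Chen, Khanna and Tan~\cite{CKT23}. Besides the two rows of Table~\ref{tab:results}, they gave a two-pass semi-streaming $1.96$-approximation, and Lemma~\ref{lem:cover} below is a restatement of their tools. The semi-streaming model, in which the whole input is read, was recently studied further by Alipour~\cite{Ali26}. For the metric Steiner tree problem, the factor $2$ was beaten with a subquadratic number of queries in~\cite{CKT23b}.

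We borrow several other ideas. The bound on candidate children in Section~\ref{sec:local} is the argument of Thorup and Zwick~\cite{TZ05} for the size of a bunch. We use the long-path decomposition of a tree~\cite{BF04}, and geometric weight classes for matchings as in~\cite{CS14}. The two properties of a random greedy independent set used in Section~\ref{sec:phi} are versions of those in~\cite{Vel24} and~\cite{ACGMW15}. Estimating matchings in a graph whose vertices are known only through an expensive oracle was considered by Bhattacharya, Kiss and Saranurak~\cite{BKS23}. The two algorithms that we use as black boxes are stated in Appendix~\ref{app:known}.

\section{Local access to the minimum spanning tree}\label{sec:local}

Put $\gamma=10^{-12}$ and $\eta=\gamma/10$. We begin by computing $\widehat W\in[(1-\eta)W,(1+\eta)W]$ with Lemma~\ref{lem:cs}, and we rescale the metric so that $\widehat W=n$. From now on $n/2\le W\le 2n$. The other parameters are
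\begin{equation}\label{eq:par}
k=n^{1/53},\quad L=10\ln n,\quad h=k^2L,\quad \Lambda=hL,\quad m=\Lambda L,\quad M=m\Lambda L,\quad B=M^2\Lambda L^3 .
\end{equation}
Up to logarithmic factors, $h,\Lambda,m$ are $k^2$, while $M$ is $k^4$ and $B$ is $k^{10}$. Let $T_\Lambda$ consist of the edges of $T$ of length at most $\Lambda$. This section proves the following theorem.

\begin{theo}\label{thm:local}
There is a randomized preprocessing with $\tO(n^2/k)$ queries that, with high probability, fixes a family of vertex-disjoint subtrees of $T_\Lambda$, called \emph{pieces}, with the following properties. Each piece has at most $B$ points and comes with one edge that attaches it to the rest of $T_\Lambda$. The edges of $T_\Lambda$ that are neither inside a piece nor attaching edges have total length $O(n/L)$. Given a point $x$, $\tO(BMn)$ queries suffice to decide whether $x$ lies in a piece and, if it does, to output the piece with its attaching edge and to scan all its points.
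\end{theo}

As a warm-up, we first recall how \tspsep{} is solved when $T$ and all distances are available.

\paragraph*{Solving \tspsep{} with full information:}
A \emph{link} is a pair of points $uv$, and it \emph{covers} the edges of $T[u,v]$. The \emph{advantage} of a set $E$ of links is
\[
\adv(E)=w\Big(\bigcup_{uv\in E}T[u,v]\Big)-\sum_{uv\in E}d(u,v).
\]
The next lemma is essentially from~\cite{CKT23}. Its short proof is in Appendix~\ref{app:cover}.

\begin{lem}\label{lem:cover}
Let $S\subseteq X$.
\begin{itemize}
\item[(i)] For every set $E$ of links within $S$, $\TSP(S)\le 2w(T\langle S\rangle)-\adv(E)/2$.
\item[(ii)] If $Y\subseteq T$ and $w_Y(T[u,v])\le\alpha\, d(u,v)$ for all $u,v\in S$, then $\TSP(S)\ge 2\big(w(T\langle S\rangle)-w(Y)\big)/\alpha$.
\item[(iii)] For every $\xi\in(0,1]$ there are a set $Y\subseteq T\langle S\rangle$ that satisfies the hypothesis of (ii) with $\alpha=1+\xi$, and a set $E$ of links within $S$ with $\adv(E)\ge\xi\, w(Y)/2$.
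\end{itemize}
\end{lem}

With full information, we apply (iii) to $S=X$. If $w(Y)$ is large, (i) gives a short tour. If it is small, (ii) shows that every tour is long. Our algorithm will imitate this procedure while seeing very little of $T$.

\subsection{Proof of Theorem~\ref{thm:local}}

\paragraph*{The samples:}
Let $R$ contain each point independently with probability $1/M$, and let $N_1$ contain each point independently with probability $1/k$. Let $N_2$ be a maximal set of points with pairwise distances greater than $k$, built greedily. The points of $N=R\cup N_1\cup N_2$ are the \emph{landmarks}. Every point is within distance $k$ of a landmark. The preprocessing consists of scanning all landmarks.

\paragraph*{The forest:}
Let $G_\Lambda$ be the graph of all pairs of length at most $\Lambda$, so that $T_\Lambda$ is its minimum spanning forest. Contract $R$ to one vertex, take the minimum spanning forest of the resulting graph, and undo the contraction. Call this forest $F$. Each edge of $F$ is the least edge across some cut of $G_\Lambda$, so $F\subseteq T_\Lambda$. The edges of $T_\Lambda\setminus F$ are the \emph{connectors}, and there are at most $|R|$ of them.

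A tree of $F$ either contains exactly one point of $R$, which we take as its root, or spans a component of $G_\Lambda$ that misses $R$. Such a component contains a landmark, and we root the tree at its landmark of least index. Thus all roots are landmarks. For a point $x$ that is not a root, $e_x$ is the edge to its parent and $D(x)$ is the set of its descendants, including $x$. The set $D(x)$ misses $R$, and $e_x$ is the only edge of $F$ that leaves it. The cut property therefore gives the following.

\begin{obs}\label{obs:exchange}
If $x$ is not a root and $z\notin D(x)$, then $e_x\preceq xz$.
\end{obs}

\paragraph*{Finding parents and children:}
The \emph{search from $x$} is Prim's algorithm in $G_\Lambda$, started at $x$ and stopped as soon as it reaches a point of $R$ or exhausts the component. By the cut property it adds only edges of $F$. It therefore reveals the path from $x$ to its root, at the cost of one scan per visited point.

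Call $v\notin R$ a \emph{candidate child} of $u\ne v$ if $uv\preceq zv$ for all $z\in R$. By Observation~\ref{obs:exchange}, every child of $u$ is a candidate child of $u$. Since $R$ has been scanned, one scan of $u$ lists all its candidate children.

\begin{lem}\label{lem:sample}
With high probability, all of the following hold.
\begin{itemize}
\item[(i)] $1\le|R|\le 2n/M$ and $|N|=O(n/k)$.
\item[(ii)] Every path of $T$ with $kL$ vertices contains a landmark.
\item[(iii)] Every search visits at most $ML$ points.
\item[(iv)] Every point is a candidate child of at most $ML$ points.
\end{itemize}
\end{lem}

The proof is in Appendix~\ref{app:sample}. For the rest of the paper we fix samples for which (i)--(iv) hold. In particular, the preprocessing makes $O(n^2/k)$ queries.

\begin{obs}\label{obs:near}
Every point $u$ has a landmark $u'$ with $w(T[u,u'])\le h$.
\end{obs}

\begin{proof}
Take a landmark $z$ with $d(u,z)\le k$. All edges of $T[u,z]$ have length at most $k$, and by Lemma~\ref{lem:sample}(ii) a landmark occurs among the first $kL$ vertices of this path.
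\end{proof}

\paragraph*{Heavy points, light points and pieces:}
The \emph{load} of a point is one plus the number of its candidate children. By Lemma~\ref{lem:sample}(iv), the total load is at most $2nML$. A point $x$ that is not a root is \emph{light} if the total load of $D(x)$ is at most $B$, and \emph{heavy} otherwise. Descendants of light points are light. The pieces are the sets $D(x)$ for which $x$ is light and its parent is not, and the attaching edge of such a piece is $e_x$.

The heavy points with no heavy child have disjoint sets of descendants, so there are at most $2nML/B$ of them. Each has a root path with at most $ML$ points, by Lemma~\ref{lem:sample}(iii). Hence
\begin{equation}\label{eq:heavy}
\sum_{x\text{ heavy}}w(e_x)\le \frac{2nM^2L^2}{B}\,\Lambda=\frac{2n}{L}.
\end{equation}
The connectors have total length at most $|R|\Lambda=O(n/L)$. Every other edge of $T_\Lambda$ is $e_x$ for a light $x$.

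To test whether a point $x$ is light, we explore $D(x)$ from the top. We scan each point that we find and give up if the accumulated load exceeds $B$. Otherwise we run the search from each of its candidate children to learn which of them are children. This takes $O(BMLn)$ queries and returns $D(x)$ if $x$ is light. A binary search along the root path of $x$ then finds the piece of $x$. This proves Theorem~\ref{thm:local}. \qed

\medskip
We refer to this procedure as an \emph{oracle call} at $x$.

\section{\tspest{} and \tspsep{} in general metrics}\label{sec:main}

\begin{theo}\label{thm:main}
There is a randomized algorithm that, given query access to any metric on $n$ points, makes $\tO(n^{2-1/53})$ queries and with probability at least $9/10$ solves \tspsep{} with $\gamma=10^{-12}$ and \tspest{} with $\alpha=2-10^{-13}$.
\end{theo}

As usual, taking the median of independent runs reduces the failure probability.

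\subsection{Proof of Theorem~\ref{thm:main}}

\subsection*{The proof idea}

Put $\beta=1/20$ and $K=\beta^{-2}=400$. We define three nonnegative quantities $\Xi$, $\Gamma$ and $\Phi$, each of which detects one kind of saving. All choices in their definitions are made in a fixed order of indices, so different oracle calls give consistent answers.

\paragraph*{Long shortcuts show up in the tour of the sample:}
Let $\ell=w(T\langle N\rangle)$, and define
\[
\Xi=2\ell-\TSP(N).
\]
We know $\TSP(N)$, since the landmarks have been scanned. To learn $\ell$, we estimate
\[
\Theta=\sum\big\{\,w(e_x):\ x\text{ is light and }D(x)\cap N=\emptyset\,\big\},
\]
which turns out to be close to $W-\ell$.

\paragraph*{Shortcuts that serve one piece can be found exactly:}
A light point $x$ is \emph{thick} if $|D(x)|>m$. A \emph{twig} is an inclusion-maximal set of the form $D(x)$ with $x$ light and not thick. Each light point is either thick or in exactly one twig, and each twig lies inside a piece. The edges of a twig $U$ are the edges $e_u$ with $u\in U$. For $u\in U$, let $\up(u)$ be the set of edges of $U$ on the path from $u$ to its root.

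Starting from $Y=\emptyset$, apply the following two rules in each piece, one after the other.
\begin{itemize}
\item[(C1)] While two points $u,v$ of the piece satisfy $w_Y(T[u,v])>(1+\beta)d(u,v)$, add $T[u,v]$ to $Y$.
\item[(C2)] While a point $u$ in a twig $U$ of the piece and a point $v\in X\setminus U$ satisfy $d(u,v)\le\Lambda$ and $w_Y(\up(u))>(1+\beta)d(u,v)$, add $\up(u)$ to $Y$.
\end{itemize}
Let $Y_1$ be the set of edges cancelled in all pieces together, and define
\[
\Gamma=w(Y_1).
\]
We write $\omega$ for $w_{Y_1}$.

Rule (C2) presumes that $T[u,v]$ contains $\up(u)$. This can fail if the path leaves $U$ through a connector. Call a twig \emph{unsafe} if it contains an endpoint of a connector, and \emph{safe} otherwise. The algorithm cannot recognize unsafe twigs, but there are at most $2|R|$ of them, and
\begin{equation}\label{eq:unsafe}
\text{the unsafe twigs have at most $2|R|m$ edges, of total length at most } 2|R|m\Lambda\le 4n/L .
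\end{equation}

\paragraph*{Cutting the twigs into shoots that behave like single vertices:}
A twig with many long branches can profit from many links at once. We therefore cancel a few more edges, so that each remaining part has only a bounded number of branches that matter.

In a twig, let every point that has children \emph{prefer} a child $c$ that maximizes the $\omega$-length of a downward path starting with $e_c$. Joining each edge $e_x$ to the edge of the preferred child of $x$ partitions the edges of the twig into vertical paths, called \emph{legs}. The \emph{base} of a leg is its upper endpoint, and its length is measured by $\omega$. No downward path that starts with the first edge of a leg is longer than that leg.

Start with $Y_2=\emptyset$. For a point $u$ of a twig, let $\psi(u)=\omega(\up(u)\setminus Y_2)$. A leg whose base $b$ lies in the twig is \emph{shallow} if $\beta\psi(b)$ is at most its length. An edge $e_x$ of a twig is a \emph{top edge} if $\up(x)\setminus Y_2=\{e_x\}$. Apply the following rule in each twig, updating $\psi$ as $Y_2$ grows.
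\begin{itemize}
\item[(C3)] While some top edge $e_x$ has at least $K$ shallow legs with base in $D(x)$, add $e_x$ to $Y_2$.
\end{itemize}
From now on $Y_2$ and $\psi$ have their final values. The \emph{shoots} are the sets $D(x)$ for the final top edges $e_x$, and $x$ is the \emph{top point} of the shoot $D(x)$. Shoots are disjoint. A point of a twig that lies in no shoot has $\psi=0$, and we also put $\psi=0$ outside the twigs. An oracle call at $u$ provides everything needed to run (C1)--(C3) in the piece of $u$.

\begin{lem}\label{lem:prune}
\begin{itemize}
\item[(i)] $\omega(Y_2)\le\beta W$.
\item[(ii)] For every shoot $U$ and every $t>0$ there is a set $J$ of edges with $\omega(J)\le Kt$ such that $\omega(\up(u)\setminus(Y_2\cup J))\le\beta\psi(u)$ for all $u\in U$ with $\psi(u)\le t$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Adding $e_x$ to $Y_2$ lowers $\psi$ by $\omega(e_x)$ at the bases of at least $K$ shallow legs. From the moment a leg of length $\lambda$ becomes shallow, the value of $\psi$ at its base can drop by at most $\lambda/\beta$ in total. The legs are edge-disjoint, so $K\omega(Y_2)\le W/\beta$.

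(ii) Let $U=D(x)$. Call a leg \emph{main} if it contains $e_x$, or if it is shallow and has its base in $U$. Since (C3) has stopped, there are at most $K$ main legs. Let $J$ consist of the edges $e_z$ on main legs with $z\in U$ and $\psi(z)\le t$. Each main leg contributes at most $t$ to $\omega(J)$.

Take $u\in U$ with $\psi(u)\le t$, and walk from $e_x$ down to $u$. All edges belong to $J$ until the walk first leaves the main legs. If it ever does, it takes the first edge of a leg that is not shallow, with base $b\in U$. The rest of the walk is at most as long as that leg, hence shorter than $\beta\psi(b)\le\beta\psi(u)$.
\end{proof}

We say that cancelling the set $J$ in (ii) \emph{prunes $U$ to depth $t$}.

\paragraph*{Shortcuts that serve two shoots give vertex cover problems:}
A \emph{conflict} is a pair $u,v$ of points in different shoots with
\[
d(u,v)\le\Lambda\qquad\text{and}\qquad \psi(u)+\psi(v)>(1+\beta)d(u,v).
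\]
Let $g$ range over the powers of two in $[1/L,\,2\Lambda]$. There are $O(\log n)$ such values, and their sum is at most $4\Lambda$. The graph $H_g$ has the shoots as vertices. Two shoots are adjacent if there is a conflict $u,v$ between them with $g/2<d(u,v)\le g$. Define
\[
\Phi=\sum_g g\cdot\vc(H_g).
\]
Section~\ref{sec:phi} shows how to estimate $\Phi$ within a constant factor. Algorithm~\ref{alg:main} tests whether $\Sigma=\Xi+\Gamma+\Phi$ is small.

\begin{algorithm}[t]
\caption{\textsc{Tour-Estimate}: \tspest{} and \tspsep{} in a general metric}\label{alg:main}
\KwIn{Query access to a metric $d$ on $X$.}
\KwOut{A verdict for \tspsep{} and an estimate $Z$ of $\TSP(X)$.}
{\bf (1)} Compute $\widehat W$ and rescale the metric so that $\widehat W=n$.\\
{\bf (2)} Run the preprocessing of Theorem~\ref{thm:local} and compute $\TSP(N)$.\\
{\bf (3)} Make oracle calls at $\Lambda L^3$ independent uniform points $x$. For each light $x$, find whether $e_x$ contributes to $\Gamma$ and to $\Theta$. Let $\widehat\Gamma$ and $\widehat\Theta$ be $n$ times the average contributions, and put $\widehat\Xi=2(\widehat W-\widehat\Theta)-\TSP(N)$.\\
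{\bf (4)} Compute $\widehat\Phi$ by Theorem~\ref{thm:phi}.\\
{\bf (5)} If $\widehat\Xi+\widehat\Gamma+\widehat\Phi\le 2\cdot10^{-5}\,\widehat W$, report \textsc{Long} and $Z=2\widehat W/(1-\eta)$. Otherwise report \textsc{Short} and $Z=(2-\gamma)\widehat W/(1-\eta)$. Undo the rescaling in $Z$.
\end{algorithm}

\subsection*{Proof of correctness}

The proof rests on three claims.

\begin{cl}\label{cl:theta}
$|\Theta-(W-\ell)|=O(n/L)$.
\end{cl}

\begin{cl}\label{cl:small}
If $\TSP(X)\ge(2-\gamma)W$, then $\Xi\le10\sqrt\gamma\,W$, $\Gamma\le 80\gamma W+o(n)$ and $\Phi\le320\gamma W+o(n)$.
\end{cl}

\begin{cl}\label{cl:long}
$\TSP(X)\ge\dfrac{2}{(1+\beta)^2}\big((1-\beta)W-800\,\Sigma\big)-o(n)$.
\end{cl}

We first derive the theorem from them. Each contribution in step (3) lies in $[0,\Lambda]$ and has mean at most $W/n\le2$. The average of $\Lambda L^3$ contributions thus has variance at most $2/L^3$. By Chebyshev's inequality, $|\widehat\Gamma-\Gamma|\le n/L$ and $|\widehat\Theta-\Theta|\le n/L$ with high probability. Together with Claim~\ref{cl:theta} and Theorem~\ref{thm:phi}, this shows that with probability at least $9/10$,
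\[
|\widehat\Gamma-\Gamma|=o(n),\qquad |\widehat\Xi-\Xi|\le2\eta W+o(n),\qquad \Phi-o(n)\le\widehat\Phi\le42\,\Phi+o(n).
\]
Assume these bounds, and recall that $W=\Theta(n)$.

Suppose $\TSP(X)\ge(2-\gamma)W$. By Claim~\ref{cl:small}, the sum tested in step (5) is at most $(10^{-5}+2\cdot10^{-8})W+o(n)$, and the algorithm reports \textsc{Long}. So the verdict \textsc{Short} implies $W\le\TSP(X)<(2-\gamma)W$. In that case $Z\ge\TSP(X)$, and
\[
\frac{Z}{\TSP(X)}\le(2-\gamma)\frac{1+\eta}{1-\eta}\le2-\frac\gamma2 .
\]
Suppose instead that the algorithm reports \textsc{Long}. Then $\Sigma\le5\cdot10^{-5}W$, and Claim~\ref{cl:long} gives $\TSP(X)\ge1.65\,W-o(n)\ge1.6\,W$. In that case $\TSP(X)\le 2W\le Z\le1.26\,\TSP(X)$. Both problems are therefore solved.

Step (1) makes $\tO(n)$ queries, step (2) makes $O(n^2/k)$, and step (3) makes $\tO(k^{16}n)$. Step (4) makes $\tO(n^2/k+k^{52}n)$. With $k=n^{1/53}$ the total is $\tO(n^{2-1/53})$. We abort any run that exceeds this budget, which happens only on the failure events already counted. It remains to prove the claims.

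\begin{proof}[Proof of Claim~\ref{cl:theta}]
Let $e$ be an edge of $T$ outside $T\langle N\rangle$. One side $U$ of $T-e$ contains no landmark, and hence no root. Every point of $U$ reaches its root along $F\subseteq T$, so it passes through $e$. Thus $e=e_x$ with $D(x)=U$, and $e$ is counted in $\Theta$ unless $x$ is heavy. By~\eqref{eq:heavy}, $\Theta\ge W-\ell-2n/L$.

Conversely, let $e_x$ be counted in $\Theta$ and belong to $T\langle N\rangle$. The side of $T-e_x$ containing $x$ has a landmark, while $D(x)$ has none. So $D(x)$ contains an endpoint $z$ of an edge of $T\setminus F$. There are at most $2(|R|+W/\Lambda)$ such endpoints. For a fixed $z$, the points $x$ in question lie on a landmark-free initial segment of the root path of $z$. There are fewer than $kL$ of them, by Lemma~\ref{lem:sample}(ii). Each has $w(e_x)\le k$, by Observation~\ref{obs:exchange} applied to a landmark within distance $k$ of $x$. These edges therefore have total length at most $2(|R|+W/\Lambda)h=O(n/L)$.
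\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:small}]
By Lemma~\ref{lem:cover}(i) with $S=X$, every set of links has advantage at most $A=2\gamma W$.

For $\Xi$, apply Lemma~\ref{lem:cover}(iii) with $S=N$ and $\xi=\sqrt\gamma$. The resulting set has $w(Y)\le2A/\xi=4\sqrt\gamma\,W$. By Lemma~\ref{lem:cover}(ii), $\TSP(N)\ge2\ell-2w(Y)-2\xi\ell\ge2\ell-10\sqrt\gamma\,W$.

For the other two quantities we use the following fact. Let $U$ be a safe twig or a shoot inside a safe twig, and write $U=D(x)$. Then $e_x$ is the only edge of $T_\Lambda$ that leaves $U$. So if $u\in U$, $v\notin U$ and $d(u,v)\le\Lambda$, the path $T[u,v]$ contains the whole path from $u$ up to and including $e_x$.

For $\Gamma$, take the links $uv$ used by (C1), and those used by (C2) in safe twigs. Each covers the edges that it newly cancelled, and these are longer in total than $(1+\beta)d(u,v)$. By~\eqref{eq:unsafe}, all these newly cancelled edges have total length at least $\Gamma-4n/L$. Hence $A\ge\frac{\beta}{1+\beta}(\Gamma-4n/L)$, which gives $\Gamma\le2A/\beta+o(n)=80\gamma W+o(n)$.

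For $\Phi$, go through the conflicts between shoots of safe twigs in order of decreasing length. Pick a conflict if neither of its shoots has been used by a conflict picked earlier. Let $E$ be the set of picked pairs. Each $uv\in E$ covers edges of its two shoots of total length at least $\psi(u)+\psi(v)$, and no shoot is used twice. Hence $\beta\sum_{uv\in E}d(u,v)\le A$.

The shoots used by picked pairs longer than $g/2$, together with all shoots of unsafe twigs, form a vertex cover of $H_g$. The powers of two below $2d(u,v)$ sum to at most $4d(u,v)$. Using~\eqref{eq:unsafe},
\[
\Phi\le 8\sum_{uv\in E}d(u,v)+4\Lambda\cdot2|R|m\le\frac{8A}{\beta}+o(n)=320\gamma W+o(n). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:long}]
We construct a set $Y\subseteq T$ with $w(Y)\le\beta W+800\,\Sigma+o(n)$ such that
\begin{equation}\label{eq:goal}
w_Y(T[u,v])\le(1+\beta)^2d(u,v)\qquad\text{for all }u,v\in X.
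\end{equation}
The claim then follows from Lemma~\ref{lem:cover}(ii). The set $Y$ is used only in the analysis. It is the union of $Y_1$, $Y_2$ and three more sets.

\smallskip\noindent\emph{The set $Y_3$.} Let $Y_3$ be given by Lemma~\ref{lem:cover}(iii) for $S=N$ and $\xi=\beta$. By Lemma~\ref{lem:cover}(i), $\Xi\ge\beta\,w(Y_3)/4$, so $w(Y_3)\le80\,\Xi$. For any $u,v\in X$, take the landmarks $u',v'$ of Observation~\ref{obs:near}. Then
\begin{equation}\label{eq:coarse}
w_{Y_3}(T[u,v])\le(1+\beta)d(u',v')+2h\le(1+\beta)d(u,v)+5h .
\end{equation}

\smallskip\noindent\emph{The set $Y_4$.} Prune every shoot to depth $2/L$. For every $g$, also prune each shoot in a minimum vertex cover of $H_g$ to depth $2g$. Let $Y_4$ be the set of edges so cancelled. By Lemma~\ref{lem:prune}(ii), $\omega(Y_4)\le2Kn/L+2K\Phi=800\,\Phi+o(n)$.

\smallskip\noindent\emph{The set $Y_5$.} Every child of a thick point is either thick or the highest point of a twig. Call a thick point \emph{plain} if it has exactly one thick child, is not an endpoint of a connector, and has no unsafe twig hanging from it. At most $n/m$ thick points have no thick child, since their sets of descendants are disjoint. At most as many have two or more thick children. So at most $2n/m+2|R|$ thick points are not plain.

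From each of these points, walk upwards until the next point that is not plain. We call the resulting path a \emph{stalk}. The stalks partition the edges $e_x$ with $x$ thick. At each end of each stalk, take the shortest run of edges whose $w_{Y_3}$-length is at least $\Lambda$, or the whole stalk if there is no such run. Each run has $w_{Y_3}$-length at most $2\Lambda$.

Let $Y_5$ consist of these runs, the connectors, the edges $e_x$ with $x$ heavy, and the edges of the unsafe twigs. By~\eqref{eq:heavy} and~\eqref{eq:unsafe},
\[
w_{Y_3}(Y_5)\le4\Lambda\Big(\frac{2n}m+2|R|\Big)+|R|\Lambda+\frac{6n}L=o(n).
\]

Adding up and using Lemma~\ref{lem:prune}(i), we get $w(Y)\le\Gamma+\beta W+80\,\Xi+800\,\Phi+o(n)$, as required. We now verify~\eqref{eq:goal} for a pair $u,v$. Each case below assumes that the earlier ones do not apply.

\begin{description}
\item[$w_{Y_3}(T{[u,v]})\ge\Lambda$:] Since $h=\Lambda/L$, inequality~\eqref{eq:coarse} gives $(1-5/L)\,w_{Y_3}(T[u,v])\le(1+\beta)d(u,v)$. This implies~\eqref{eq:goal} for large $n$.

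\item[$d(u,v)>\Lambda$:] Here $w_Y(T[u,v])<\Lambda<d(u,v)$.

\item[$u$ and $v$ lie in the same piece:] Inequality~\eqref{eq:goal} holds because (C1) has stopped.

\item[All other pairs:] The path $T[u,v]$ lies in $T_\Lambda$. Suppose that it shares an edge with a stalk. If it contained neither end of the stalk, it would stay among the interior points of the stalk, which are plain, and the safe twigs hanging from them. All these points lie in one piece, a contradiction. So the path meets the stalk in a run that starts at an end of the stalk. This run has $w_{Y_3}$-length less than $\Lambda$, and is therefore contained in $Y_5$.

It follows that every edge of $T[u,v]$ outside $Y$ belongs to a safe twig. Only one edge of $T_\Lambda$ leaves a safe twig, so such a twig contains $u$ or $v$. The two points are not in the same twig. Hence all uncancelled edges of the path lie in $\up(u)\cup\up(v)$, where $\up(\cdot)$ is empty outside the twigs, and
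\[
w_Y(T[u,v])\le\psi(u)+\psi(v).
\]
Because (C2) has stopped, each of $\psi(u)$ and $\psi(v)$ is at most $(1+\beta)d(u,v)$. So we are done unless $u,v$ is a conflict.

If it is a conflict, one of its two shoots, say that of $u$, was pruned to a depth of at least $2d(u,v)\ge\psi(u)$. Indeed, either $d(u,v)\le1/L$, or the two shoots are adjacent in $H_g$ for the least power of two $g\ge d(u,v)$. By Lemma~\ref{lem:prune}(ii),
\[
w_Y(T[u,v])\le\beta\psi(u)+\psi(v)\le(1+\beta)^2d(u,v). \qedhere
\]
\end{description}
\end{proof}

\begin{rem}\label{rem:time}
The only step that takes more than polynomial time is the computation of $\TSP(N)$. It can be replaced by the value of the Held--Karp linear program on $N$. This value is at most $\TSP(N)$, and it satisfies Lemma~\ref{lem:cover}(ii) because a feasible solution has weight at least $2$ across every cut. The proof uses no other property of $\TSP(N)$.
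\end{rem}

\section{Estimating $\Phi$ from a random sample of the shoots}\label{sec:phi}

The graph $H_g$ may be dense. Learning one shoot takes an oracle call, so we can learn only a small fraction of them. We let a random sample account for the dense part of the graph and explore the rest exactly.

\begin{theo}\label{thm:phi}
After the preprocessing of Theorem~\ref{thm:local}, $\tO(n^2/k+k^{52}n)$ queries suffice to compute a number $\widehat\Phi$ such that $\Phi-o(n)\le\widehat\Phi\le42\,\Phi+o(n)$ with probability at least $19/20-o(1)$.
\end{theo}

\begin{proof}
Put $P=BMk$, $\Delta=P\Lambda L^2$ and $\varepsilon=1/(\Lambda L)$. Up to logarithmic factors, these are $k^{15}$, $k^{17}$ and $k^{-2}$. We treat each $g$ separately. We identify a shoot with its top point and regard all other points as isolated vertices, so that $H_g$ is a graph on $X$.

For a shoot $U$ and a point $v\notin U$, define
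\[
a(U,v)=\min\big\{(1+\beta)d(u,v)-\psi(u):\ u\in U,\ g/2<d(u,v)\le\min\{g,\Lambda\}\big\}.
\]
We set $a(U,v)=\infty$ if there is no such $u$ or if $v\in U$. Two shoots $U,U'$ are adjacent in $H_g$ if and only if $\psi(v)>a(U,v)$ for some $v\in U'$. One oracle call at the top point of $U$ gives $a(U,v)$ for \emph{all} $v\in X$. No knowledge of the piece of $v$ is needed for this.

\paragraph*{The sample:}
Start with $I=\emptyset$. Call a shoot \emph{blocked} if it has a neighbor in $I$, and \emph{free} if it is neither blocked nor in $I$. Draw $n/P$ independent uniform points, one at a time, and make an oracle call at each. Whenever the drawn point is the top point of a free shoot, add that shoot to $I$. At the end, compute for every $v\in X$ the number
\[
a^*(v)=\min_{U\in I}a(U,v),
\]
which is $\infty$ if $I$ is empty. A shoot $U'$ is blocked exactly when $\psi(v)>a^*(v)$ for some $v\in U'$. Let $b_g$ be the final number of blocked shoots.

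\begin{cl}\label{cl:blocked}
$\E[b_g]\le2\,\vc(H_g)$.
\end{cl}

\begin{proof}
Fix a minimum vertex cover $C$ of $H_g$. Consider one draw, and suppose that the currently free shoots span $f$ edges. A free shoot with $j$ free neighbors becomes blocked with probability $j/n$. So the expected number of newly blocked shoots is $2f/n$. Each of the $f$ edges has an endpoint in $C$, so the expected number of newly blocked shoots in $C$ is at least $f/n$. Summing over the draws, $\E[b_g]$ is at most twice the expected number of blocked shoots in $C$, which is at most $2|C|$.
\end{proof}

\begin{cl}\label{cl:sparse}
With probability at least $1-n^{-7}$, every $v\in X$ has at most $PL$ free shoots $U$ with $a(U,v)<a^*(v)$.
\end{cl}

\begin{proof}
Fix $v$ and one of the at most $n+1$ possible values $t$ of $a^*(v)$. Suppose that at the end $a^*(v)=t$ and more than $PL$ shoots with $a(U,v)<t$ are free. The set of free shoots only shrinks, so before each draw more than $PL$ such shoots were free. No draw hit the top point of a shoot that was then free and had $a(U,v)<t$, for this would have made $a^*(v)<t$. This event has probability at most $(1-PL/n)^{n/P}\le e^{-L}=n^{-10}$. A union bound over $v$ and $t$ finishes the proof.
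\end{proof}

\paragraph*{The low degree part:}
For a free shoot $U$, let $Q(U)=\{v\in X: a(U,v)<a^*(v)\}$. If a free shoot $U'$ is adjacent to $U$, then some $v\in U'$ has $a(U,v)<\psi(v)\le a^*(v)$. So every free neighbor of $U$ meets $Q(U)$.

Call a free shoot $U$ \emph{crowded} if $|Q(U)|>\Delta$. By Claim~\ref{cl:sparse}, the sizes $|Q(U)|$ sum to at most $nPL$, so at most $nPL/\Delta=\varepsilon n$ shoots are crowded. Let $H_g'$ be the graph on $X$ that keeps only the edges of $H_g$ between free shoots that are not crowded. It has maximum degree at most $\Delta$. Every edge of $H_g$ outside $H'_g$ has a blocked or a crowded endpoint. Hence
\begin{equation}\label{eq:vc}
\vc(H'_g)\le\vc(H_g)\le b_g+\varepsilon n+\vc(H'_g).
\end{equation}

One oracle call tells whether a shoot is blocked, free or crowded. The adjacency list of $U$ in $H'_g$ is obtained with at most $\Delta+1$ calls, one for $U$ and one at each point of $Q(U)$.

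\paragraph*{The estimate:}
Make oracle calls at $L/\vareps^2$ fresh uniform points. By Hoeffding's inequality, they give $\widehat b_g$ with $|\widehat b_g-b_g|\le\varepsilon n$, except with probability $O(n^{-20})$. Run the algorithm of Lemma~\ref{lem:beh} on $H'_g$ to obtain $\widehat c_g$ with $\vc(H'_g)\le\widehat c_g\le2\,\vc(H'_g)+\varepsilon n$. Output
\[
\widehat\Phi=\sum_g g\,(\widehat b_g+\widehat c_g).
\]
We have $\varepsilon n\sum_g g\le4n/L$. So by~\eqref{eq:vc}, with high probability,
\[
\Phi-O(n/L)\le\widehat\Phi\le\sum_g g\,b_g+2\Phi+O(n/L).
\]
By Claim~\ref{cl:blocked} and Markov's inequality, $\sum_g g\,b_g\le40\,\Phi$ with probability at least $19/20$. This proves the stated accuracy.

For each of the $O(\log n)$ values of $g$, the sample takes $n/P$ oracle calls and the estimate takes $\tO(\Delta^2/\varepsilon^2)=\tO(k^{38})$ calls. Each call makes $\tO(BMn)=\tO(k^{14}n)$ queries. The total is $\tO(n^2/k+k^{52}n)$.
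\end{proof}

\section{Conclusion and Discussion}

We have shown that the cost of an optimal tour in an arbitrary metric can be estimated within a constant factor below $2$ using $\tO(n^{2-1/53})$ distance queries. The algorithm never finds a spanning tree. It reads the long shortcuts from the tour of a sample, finds the short ones inside a few pieces, and estimates the competition between pieces from a sample of the shoots.

Our gain over $2$ is very small and our exponent is close to $2$. We have optimized neither, and we prove no lower bound. Two questions remain. First, is a factor below $2$ possible with $\tO(n)$ queries, as it is for metrics of unweighted graphs? Our parameter $k$ balances the cost of scanning the landmarks against the cost of oracle calls, so a near-linear bound seems to need a different way to access the tree. Second, what is the best factor possible with $o(n^2)$ queries? It is bounded away from $1$ by~\cite{CKK20}, and now also from $2$. An accurate estimate of the Held--Karp bound with subquadratically many queries would bring it close to $3/2$.

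\appendix

\section{Some known results}\label{app:known}

\begin{lem}[\cite{CS09}]\label{lem:cs}
For every constant $\eta>0$ there is a randomized algorithm that makes $\tO(n)$ distance queries to an $n$-point metric and, with high probability, estimates the MST weight within a factor $1\pm\eta$.
\end{lem}

\begin{lem}[\cite{Beh21}]\label{lem:beh}
Let $H$ be an $n$-vertex graph of average degree at most $\Delta\ge1$, accessed by degree queries and queries for the $i$-th neighbor of a vertex. For every $\varepsilon>0$ there is a randomized algorithm that makes $\tO(\Delta/\varepsilon^2)$ queries and, with probability $1-1/\mathrm{poly}(n)$, outputs a number between $\vc(H)$ and $2\,\vc(H)+\varepsilon n$.
\end{lem}

In both lemmas, the stated success probability can be obtained from a constant one by taking a median of $O(\log n)$ runs.

\section{Proof of Lemma~\ref{lem:cover}}\label{app:cover}

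(i) Let $E'$ contain each link of $E$ independently with probability $1/2$. Form a multigraph from $T\langle S\rangle$, the links of $E'$, and a second copy of each edge of $T\langle S\rangle$ that is covered by an even number of links of $E'$. Modulo $2$, this multigraph is the sum of the cycles formed by the links of $E'$ with their tree paths, so all its degrees are even. It is also connected. Shortcutting an Euler tour gives a tour of $S$ of no greater length. An edge covered by $E$ is doubled with probability $1/2$, and every other edge is always doubled. The expected length of the multigraph is therefore $2w(T\langle S\rangle)-\adv(E)/2$.

(ii) Each edge of $T\langle S\rangle$ splits $S$ into two nonempty parts, so at least two edges of any tour of $S$ cover it. Summing the hypothesis over the edges of an optimal tour gives $\alpha\,\TSP(S)\ge2w_Y(T\langle S\rangle)\ge2(w(T\langle S\rangle)-w(Y))$.

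(iii) Start with $Y=E=\emptyset$. While some $u,v\in S$ have $w_Y(T[u,v])>(1+\xi)d(u,v)$, add $uv$ to $E$ and $T[u,v]$ to $Y$. At the end, $E$ covers exactly $Y$ and has total length at most $w(Y)/(1+\xi)$. So $\adv(E)\ge\xi\,w(Y)/(1+\xi)\ge\xi\,w(Y)/2$. \qed

\section{Proof of Lemma~\ref{lem:sample}}\label{app:sample}

(i) The Chernoff bound gives $1\le|R|\le2n/M$ and $|N_1|\le2n/k$ with high probability. If $|N_2|\ge2$, then $k|N_2|\le\TSP(N_2)\le2W\le4n$.

(ii) A fixed set of $kL$ points misses $N_1$ with probability at most $e^{-L}=n^{-10}$, and $T$ has at most $n^2$ paths.

(iii) The order in which Prim's algorithm from $x$ visits its component of $G_\Lambda$ does not depend on $R$. If the component has more than $ML$ points, the first $ML$ of them miss $R$ with probability at most $n^{-10}$. Take a union bound over $x$.

(iv) Fix $v$ and list the points $u\ne v$ in the order $\prec$ of the pairs $uv$. The first $ML$ points miss $R$ with probability at most $n^{-10}$. If they meet $R$, then $v$ is not a candidate child of any later point. Take a union bound over $v$. \qed

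\end{document}
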